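\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\eps{\varepsilon}
\newcommand\R{{\mathbb{R}}}
\newcommand\cN{{\mathcal{N}}}
\newcommand\cT{{\mathcal{T}}}
\newcommand\cD{{\mathcal{D}}}
\newcommand{\av}[1]{\langle{#1}\rangle}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}
\title[Rough solutions of the focusing mass-critical gKdV]{Rough solutions of the focusing mass-critical generalized KdV equation below the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the focusing quintic Korteweg--de Vries equation is globally well-posed in $H^s(\R)$, for every $s>0$, when the mass is less than that of the ground state $Q$. At the endpoint $s=0$ we prove global existence and scattering for $\|u_0\|_{L^2}\leq(3/4)^{1/4}\|Q\|_{L^2}$. Both results rest on a refined Strichartz inequality that decouples the dyadic frequency annuli of a nonlinear solution over long times.
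\end{abstract}
\maketitle

\section{Introduction}

We study the focusing mass-critical generalized Korteweg--de Vries equation
\begin{equation}\label{E:kdv}
\begin{cases}
u_t+u_{xxx}+(u^5)_x=0,\\
u(0)=u_0\in L^2_x(\R),
\end{cases}
\end{equation}
where $u$ is real-valued. It conserves the mass and the energy,
$$
M(u)=\int u^2\,dx,\qquad E(u)=\int e(u)\,dx,\qquad e(u)=u_x^2-\tfrac13u^6,
$$
and the scaling $u\mapsto\lambda^{1/2}u(\lambda^3t,\lambda x)$ preserves both the equation and the mass. The ground state $Q=(3\operatorname{sech}^22x)^{1/4}$ has mass $\sqrt3\pi/2$, and the sharp Gagliardo--Nirenberg inequality \cite{W} reads
\begin{equation}\label{E:GN}
E(f)\geq\Bigl(1-\frac{M(f)^2}{M(Q)^2}\Bigr)\|f_x\|_{L^2_x}^2.
\end{equation}
Hence $H^1_x$ solutions with $M(u)<M(Q)$ are global. The threshold is sharp: Martel, Merle and Rapha\"el \cite{MMR} constructed a solution of mass $M(Q)$ that blows up in finite time. Kenig, Ponce and Vega \cite{KPV93} proved local well-posedness in $H^s_x$ for every $s\geq0$, and it has since been expected that rough solutions below the threshold are global too.

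Our main result (Theorem~\ref{T:gwp}) proves this for every $s>0$. It was proved for $s>\frac34$ by Fonseca, Linares and Ponce \cite{FLP} and for $s>\frac35$ by Farah \cite{F}. The best earlier range known to us is $s>\frac6{13}$, due to Miao, Shao, Wu and Xu \cite{MSWX}.

At $s=0$, solutions with $M(u)<M(Q)$ are conjectured to be global and to scatter; see Killip, Kwon, Shao and Visan \cite{KKSV}. Dodson \cite{D17} proved the defocusing analogue. In the focusing case, Dodson and Gavrus \cite{DG} showed that such solutions cannot remain near the solitons, but to our knowledge scattering has been available only for small data, even in $H^1_x$. We prove it (Theorem~\ref{T:scatter}) whenever
$$
\|u_0\|_{L^2_x}\leq(\tfrac34)^{1/4}\|Q\|_{L^2_x}=0.9306\ldots\times\|Q\|_{L^2_x}.
$$
This falls short of the full endpoint conjecture. For the remaining masses we show only that a counterexample can be taken to have finite energy (Theorem~\ref{T:minimal}).

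Our argument has a parallel in the treatment of higher order dispersion by Jiang, Shao and Stovall \cite{JSS}. They decouple dyadic frequency annuli, rescale each annulus to unit size, where the characteristic surface is uniformly curved, and control separated frequencies by a bilinear estimate. This yields a refined Strichartz inequality for free waves, and from it a profile decomposition in which a profile is either compact or approaches a Schr\"odinger wave. Our estimates for solutions of \eqref{E:kdv} resemble the first three steps. The last step has an Airy counterpart \cite{Shao,KKSV}, which we use at the endpoint.

The argument is arranged as follows. Section~\ref{S:refined} contains the refined inequality (Proposition~\ref{P:refined}). Its bilinear ingredient is an interaction identity of the kind introduced by Planchon and Vega \cite{PV}. Dodson \cite{D16} and Ifrim and Tataru \cite{IT} have applied such identities to frequency pieces of nonlinear solutions. In Section~\ref{S:gwp} we iterate the inequality and find that a truncated energy, as in the $I$-method \cite{CKSTT}, is almost conserved for an arbitrarily large power of the truncation frequency.

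Section~\ref{S:minimal} treats minimal counterexamples to scattering. There we borrow from Dodson the notion of a long-time Strichartz estimate \cite{D12} and the device of flattening the frequency scale \cite{D15}. In Section~\ref{S:scatter} we exclude these counterexamples by comparing the centres of mass and energy. Tao \cite{Tao} showed that their difference is monotone for the defocusing equation. The new point is that a completed square, with a coefficient built from $\int^xu^4$, gives monotonicity for large focusing solutions.

\section{A refined Strichartz inequality for solutions}\label{S:refined}

Let $W(t)=e^{-t\partial_x^3}$ and $S(I)=L^5_xL^{10}_t(I\times\R)$. We use the following facts from \cite{KPV93,KPV00}; see also \cite{KKSV}. First,
\begin{equation}\label{E:free}
\||\partial_x|^{1/6}W(t)f\|_{L^6_{t,x}}+\||\partial_x|^{-1/4}W(t)f\|_{L^4_xL^\infty_t}\lesssim\|f\|_{L^2_x}.
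\end{equation}
Second, if $w_t+w_{xxx}=g_x$ on $I$ and $t_*\in I$, then
\begin{equation}\label{E:lin}
\|w\|_{L^\infty_tL^2_x}+\|w\|_{S(I)}+\|w_x\|_{L^\infty_xL^2_t}\lesssim\|w(t_*)\|_{L^2_x}+\|g\|_{L^1_xL^2_t}.
\end{equation}
Each $u_0\in L^2_x$ has a unique maximal solution. On compact subintervals of its lifespan, this solution lies in $C_tL^2_x\cap S$ and depends continuously on $u_0$. If $\|W(t-t_*)u(t_*)\|_{S(I)}$ is small, then $u$ exists on $I$ and $\|u\|_{S(I)}$ is at most twice as large. A maximal solution with finite $S$ norm is global and scatters. Regularity in $H^s_x$ persists, with continuous dependence, and $H^1_x$ solutions conserve $E$.

All solutions in this article have mass less than $M(Q)$. The letters $N,K$ denote dyadic numbers. The multiplier $P_{\leq N}$ has symbol $\varphi(\xi/N)$, where $\varphi$ is smooth, even, decreasing in $|\xi|$, equal to $1$ on $[-1,1]$, and supported in $[-2,2]$. We put $P_N=P_{\leq N}-P_{\leq N/2}$ and write $u_N=P_Nu$, $u_{\leq N}=P_{\leq N}u$, $u_{>N}=u-u_{\leq N}$.

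\begin{definition}
Let $u$ be a solution on an interval $I$. We set
$$
[w]_I=\sup_{z\in\R}\|u(t,x+z)^2w(t,x)\|_{L^2_{t,x}(I\times\R)},\qquad Y_I(N)=\sup_{K\geq N}K^{1/2}[u_K]_I,
$$
$$
\tau_t(L)=\|\widehat u(t)\|_{L^2(|\xi|\geq L)},\qquad \tau_I(L)=\sup_{t\in I}\tau_t(L).
$$
\end{definition}

We omit $I$ when it is fixed. Both $[w]_I^2$ and $Y_I(N)^2$ are subadditive in $I$. The seminorm $[\,\cdot\,]$ is monotone in $|w|$ and invariant under spatial translations.

By an \emph{average} of $w$ we mean its convolution in $x$ with a measure of total variation $O(1)$. Averaging is bounded for $[\,\cdot\,]$. If $f_1,\dots,f_4$ are averages of $u$, the Minkowski and Cauchy--Schwarz inequalities give
\begin{equation}\label{E:holder}
\|f_1f_2w\|_{L^2_{t,x}}\lesssim[w],\qquad \iint|f_1f_2f_3f_4ww'|\,dx\,dt\lesssim[w][w'].
\end{equation}
In particular,
\begin{equation}\label{E:L6}
\|u_{>N}\|_{L^6_{t,x}}^3\lesssim[u_{>N}]\lesssim N^{-1/2}Y(N).
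\end{equation}
Placing five factors in $S$ and one in $L^\infty_xL^2_t$, we obtain from \eqref{E:lin}
\begin{equation}\label{E:base}
Y_I(N)^2\lesssim\|u\|_{S(I)}^4\bigl(1+\|u\|_{S(I)}^5\bigr)\sup_{K\geq N}\|u_K\|_{S(I)}.
\end{equation}
Thus on a compact interval $Y$ is finite and $u\in L^6_{t,x}$. Frequency truncations of $u$ are then absolutely continuous in time with values in every $H^k_x$, which justifies the computations below.

\begin{proposition}[Refined Strichartz]\label{P:refined}
There is a dyadic $\delta\leq2^{-7}$ such that for each $\gamma>0$ the following holds for some $\eta\in(0,\frac12)$. Let $u$ be a solution on a compact interval $I$, and suppose that
\begin{equation}\label{E:hyp}
Y_I(\delta N)\leq\eta,\qquad \tau_I(\eta^2N)\leq\eta.
\end{equation}
Then for every $t_*\in I$,
\begin{align}
Y_I(N)&\leq\gamma\bigl(\tau_{t_*}(N/2)+Y_I(\delta N)\bigr)\leq2\gamma\eta,\label{E:gain}\\
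\|u_N\|_{L^\infty_tL^2_x}&\lesssim\tau_{t_*}(N/2)+Y_I(\delta N).\label{E:size}
\end{align}
\end{proposition}

The length of $I$ plays no role, and $\delta$ does not depend on $\gamma$. After rescaling, we will need the following estimate at unit frequency.

\begin{lemma}\label{L:bilinear}
There is a dyadic $\eps\leq1$ with the following property. Let $\delta=2^{-7}\eps$, and let $u$ be a solution on a compact interval. Let $w$ be either $P_1u$ or $W(t)\partial_xP_1f$ with $f$ real and $\|f\|_{L^2_x}\leq1$. Then
$$
\sup_z\|u_{\leq\eps}(t,x)\,w(t,x+z)\|_{L^2_{t,x}}\lesssim\|w\|_{L^\infty_tL^2_x}+[w]+Y(\delta).
$$
\end{lemma}

We first deduce the proposition.

\begin{proof}[Proof of Proposition~\ref{P:refined}]
The hypotheses persist when $N$ increases, and the right sides of the conclusions decrease. So it suffices to bound $N^{1/2}[u_N]$ in place of $Y(N)$, and by scaling we may take $N=1$. Then $\|u_{\leq\eps}\|_{L^\infty_{t,x}}\lesssim\eta$ by \eqref{E:hyp} and Bernstein's inequality. Split the weight in $[w]$ at frequency $\eps$. By the lemma and \eqref{E:L6},
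$$
[w]\lesssim\eta\bigl(\|w\|_{L^\infty_tL^2_x}+[w]+Y(\delta)\bigr)+Y(\delta)^{2/3}\|w\|_{L^6_{t,x}}.
$$
For small $\eta$, both kinds of $w$ in the lemma therefore satisfy
\begin{equation}\label{E:absorb}
[w]\lesssim\eta^{2/3}\bigl(\|w\|_{L^\infty_tL^2_x}+\|w\|_{L^6_{t,x}}+Y(\delta)\bigr).
\end{equation}

Let $l=u_{\leq\delta}$, $h=u-l$ and $V=u^2+l^2$. For free waves, \eqref{E:absorb} and \eqref{E:free} give
\begin{equation}\label{E:weighted}
\|V\,W(t)\partial_xP_1f\|_{L^2_{t,x}}\lesssim\|f\|_{L^2_x}.
\end{equation}
We have $P_1(l^5)=0$, and $u^5-l^5=VG$ with $|G|\lesssim V|h|$. Hence
$$
(\partial_t+\partial_x^3)P_1u=-\partial_xP_1(VG),\qquad \|G\|_{L^2_{t,x}}\lesssim[h]\lesssim Y(\delta).
$$
The dual of \eqref{E:weighted} bounds the Duhamel integral in $L^\infty_tL^2_x$. Composing that dual with \eqref{E:free} and applying the Christ--Kiselev lemma \cite{CK}, which is allowed since $2<6$, bounds it in $L^6_{t,x}$. Thus
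$$
\|P_1u\|_{L^\infty_tL^2_x}+\|P_1u\|_{L^6_{t,x}}\lesssim\tau_{t_*}(\tfrac12)+Y(\delta).
$$
This proves \eqref{E:size}. Inserting it into \eqref{E:absorb} proves \eqref{E:gain} when $\eta$ is small enough.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:bilinear}]
Put $P=P_{\leq\eps}$, $v=Pu$, $l=u_{\leq\delta}$ and $h=u-l$. Let $\beta<\infty$ be the supremum to be estimated, and write $w^z=w(t,x+z)$. Since $w$ is an average of $w_x$ and $\eps^{-1}v_x$ is an average of $v$,
\begin{equation}\label{E:transverse}
\sup_z\|vw^z_x\|_{L^2_{t,x}}\gtrsim\beta,\qquad \sup_z\|v_xw^z\|_{L^2_{t,x}}\lesssim\eps\beta,
\end{equation}
with constants independent of $\eps$. Fix $\eps$ so that the second supremum is at most half the first. From now on constants may depend on $\eps$.

Fix $z$ and drop it from the notation. We have $w_t+w_{xxx}=g_x$, where $g$ is zero or a translate of $-P_1(u^5-l^5)$. Let $\Phi=\int_{-\infty}^xv^2$ and $\Psi=\int_x^\infty w^2$. The identity $2ww_{xxx}=((w^2)_{xx}-3w_x^2)_x$ and its analogue for $v$ yield
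\begin{equation}\label{E:interaction}
\frac d{dt}\int\Phi w^2=-3\int v^2w_x^2+3\int v_x^2w^2-2\int(\Phi w)_xg-2\int\Psi v\,\partial_xP(u^5).
\end{equation}
We integrate in time. The boundary terms are $O(\|w\|_{L^\infty_tL^2_x}^2)$. As $\Phi$ and $\Phi_x$ are bounded, \eqref{E:holder} bounds the term with $g$ by $[w][h]$.

The last term is sextic in $u$, and we expand it using $u=l+h$. Terms with at least two factors of $h$ are $O([h]^2)$ by \eqref{E:holder}. The term without $h$ is
$$
\iint\Psi\,l\,(l^5)_x=\tfrac56\iint w^2l^6\lesssim[w]^2.
$$
The terms with exactly one $h$ add up to $\iint\Psi\,\Gamma(h)$, where
$$
\Gamma(h)=(Ph)(l^5)_x+5l\,\partial_xP(l^4h).
$$
Split $h=h'+h''$ with $h'=P_{\leq\eps/4}h$. In $\Gamma(h')$ the operator $P$ acts as the identity, so $\Gamma(h')=5(l^5h')_x$. The Fourier transform of $\Gamma(h'')$ vanishes for $|\xi|\leq\eps/8$, so $\Gamma(h'')$ is the derivative of one of its own averages.

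In both cases we move the derivative onto $\Psi$, which produces $w^2$. We put one factor of $w$ and one factor of $l$ or $l_x$ in $L^\infty_{t,x}$ and apply \eqref{E:holder} to the rest. These terms are therefore $O([w][h])$.

Taking the supremum over $z$ and using \eqref{E:transverse}, we get $\beta\lesssim\|w\|_{L^\infty_tL^2_x}+[w]+[h]$. Finally, $[h]\lesssim Y(\delta)$.
\end{proof}

\section{Global well-posedness}\label{S:gwp}

\begin{theorem}[Global well-posedness]\label{T:gwp}
Let $0<s<1$, and let $u_0\in H^s_x$ satisfy $M(u_0)<M(Q)$. Then the solution of \eqref{E:kdv} is global and belongs to $C(\R;H^s_x)$. For every $\alpha>0$,
$$
\|u(t)\|_{H^s_x}\leq C(1+|t|)^\alpha,
$$
where $C$ depends only on $s$, $\alpha$, $M(u_0)$ and $\|u_0\|_{H^s_x}$.
\end{theorem}

The truncation $v=u_{\leq N}$ solves
\begin{equation}\label{E:v}
v_t+v_{xxx}+(v^5)_x=-\cN_x,\qquad \cN=P_{\leq N}(u^5)-v^5.
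\end{equation}
Its energy is controlled by the next lemma, which we prove after the theorem.

\begin{lemma}\label{L:energy}
If $u$ is a solution on a compact interval $I$ and $t,t'\in I$, then
$$
|E(u_{\leq N}(t))-E(u_{\leq N}(t'))|\lesssim N^2\,Y_I(\delta N)^2.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:gwp}]
By the symmetry $(t,x)\mapsto(-t,-x)$ we need only consider $t\geq0$. Fix $\sigma\geq1$ and an integer $k\geq8(\sigma+4)/s$. Apply Proposition~\ref{P:refined} with $\gamma=\frac12\delta^{k/2}$, and let $\eta_0$ be small compared with the resulting $\eta$. Constants may depend on these parameters, on $M(u_0)$ and on $\|u_0\|_{H^s_x}$.

Let $N$ be large and put $L=N^{1-s/2}$. Suppose that $u$ exists on $I=[0,T]$, where $T\leq N^\sigma$, and that
\begin{equation}\label{E:boot}
\tau_I(L)\leq\eta_0.
\end{equation}
We will improve this to $\tau_I(L)\lesssim N^{-s/2}$.

If $\widehat f$ is supported in $[-L,L]$, then \eqref{E:free} and Bernstein's inequality give $\|W(t)f\|_{L^5_xL^\infty_t}\lesssim L^{3/10}\|f\|_{L^2_x}$. By H\"older's inequality in time and \eqref{E:boot}, there is $c>0$ such that $u$ extends a time $cL^{-3}$ beyond each point of $I$, with $S$ norm $O(\eta_0)$ on that interval. By \eqref{E:base}, we have $Y_J(K)\leq\eta$ for all $K$ whenever $J\subset I$ and $|J|\leq cL^{-3}$.

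Let $K_0$ be the least dyadic number with $\eta^2K_0\geq L$. We claim that for every $i\geq0$,
\begin{equation}\label{E:iterate}
Y_J(\delta^{-i}K_0)\leq\eta\quad\text{whenever }J\subset I\text{ and }|J|\leq c\,\delta^{-ki}L^{-3}.
\end{equation}
If this holds for $i$, then \eqref{E:gain} gives $Y_J(\delta^{-i-1}K_0)^2\leq\delta^k\eta^2$ on the same intervals. Adding over $\delta^{-k}$ of them proves it for $i+1$.

Take the least $i$ with $\delta^{-i}\geq N^{s/8}$. Then $\delta^{-ki}\geq N^{\sigma+4}$, so \eqref{E:iterate} applies to $J=I$. That is,
$$
Y_I(K_*)\leq\eta\quad\text{for some }K_*\sim N^{1-3s/8}.
$$
Proposition~\ref{P:refined} now applies on all of $I$ at every frequency $K\geq K_*/\delta$. We iterate \eqref{E:gain} with $t_*=0$ and use $\gamma\leq\delta^4$ to obtain
$$
Y_I(K)\lesssim\Bigl(\frac{K_*}K\Bigr)^4+\sum_{K_*\leq K'\leq K}\Bigl(\frac{K'}K\Bigr)^4\tau_0(K'/2),\qquad K\geq K_*.
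$$
Here $(K_*/N)^4\sim N^{-3s/2}$, and $\sum_KK^{2s}\tau_0(K/2)^2\lesssim\|u_0\|_{H^s_x}^2$. By Young's inequality and \eqref{E:size},
\begin{equation}\label{E:high}
\sum_{K\geq\delta N}K^{2s}Y_I(K)^2+\sum_{K\geq N}K^{2s}\|u_K\|_{L^\infty_tL^2_x}^2\lesssim1.
\end{equation}

Since $E(P_{\leq N}u_0)\lesssim N^{2-2s}$, Lemma~\ref{L:energy}, \eqref{E:high} and \eqref{E:GN} give $\|\partial_xu_{\leq N}\|_{L^\infty_tL^2_x}\lesssim N^{1-s}$. Therefore
$$
\tau_I(L)\lesssim L^{-1}N^{1-s}+N^{-s}\lesssim N^{-s/2}.
$$

For large $N$, \eqref{E:boot} holds strictly when $T=0$, and its left side is continuous in $T$. The improvement just proved, together with the uniform extension time $cL^{-3}$, shows that $u$ exists on $[0,N^\sigma]$ and satisfies \eqref{E:boot} there. By \eqref{E:high}, $u$ is continuous in $H^s_x$ on this interval, with norm $O(N^s)$. As $N$ and $\sigma$ may be arbitrarily large, the theorem follows.
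\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:energy}]
Rescale to $N=1$ and put $P=P_{\leq1}$. By \eqref{E:v},
$$
\frac d{dt}E(v)=2\int(v_{xx}+v^5)\,\cN_x.
$$
We regard $\cN$ as the diagonal of the multilinear map $P(f_1\cdots f_5)-Pf_1\cdots Pf_5$. The integral is then the sum of a form of degree six and a form of degree ten in $u$. Expand both using $l=u_{\leq\delta}$ and $h=u-l$.

Consider a term with at most one $h$. The frequencies add up to zero, so only frequencies of $h$ of size at most $18\delta$ contribute. Every $P$ then acts as the identity, and the term vanishes.

In the other terms, all derivatives fall on functions of frequency $O(1)$, so they act as averages. The sextic terms are $O([h]^2)$ by \eqref{E:holder}.

In a term of degree ten, every factor $l$ or $Ph$ is bounded by Bernstein's inequality, and at least five factors are of this kind. Select two factors containing $h$, including an unprojected one if there is one. At least four bounded factors remain. We place four of them in $L^\infty_{t,x}$ and again obtain $O([h]^2)$ from \eqref{E:holder}. Now apply \eqref{E:L6}.
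\end{proof}

\section{Minimal counterexamples to scattering}\label{S:minimal}

Let $M_c$ be the supremum of those $m\leq M(Q)$ for which the solutions of mass less than $m$ have uniformly bounded $S$ norm on their lifespans. The small data theory gives $M_c>0$, and the scattering conjecture says that $M_c=M(Q)$.

\begin{theorem}[Counterexample with finite energy]\label{T:minimal}
Suppose that $M_c<M(Q)$. Then there are a solution $U\in C(\R;H^1_x)$ of mass $M_c$, a Lipschitz function $x(t)$ on $[0,\infty)$, and a sequence of times $T\to\infty$ along which
\begin{gather}
\int_0^T\|U\|_{H^2_x}^2\,dt\lesssim T\lesssim\int_0^T\|U\|_{L^{10}_x}^{10}\,dt,\label{E:means}\\
\sup_{0\leq t\leq T}\int_{|x-x(t)|\geq T^{2/5}}U^2\,dx\to0.\label{E:tight}
\end{gather}
\end{theorem}

The solution $U$ is bounded in $H^1_x$ and does not decay in $L^{10}_x$, so it does not scatter. Thus the conjecture in $L^2_x$ would follow from scattering for $H^1_x$ data.

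We start from the theorem of Killip, Kwon, Shao and Visan \cite{KKSV}, which is proved with the profile decomposition of \cite{Shao}. To handle the profiles that approach Schr\"odinger waves, it assumes spacetime bounds for the one dimensional mass-critical nonlinear Schr\"odinger equation below its ground state. Dodson \cite{D15} has since proved those bounds. Each of the three scenarios of \cite{KKSV} gives the following statement after applying a symmetry.

\begin{theorem}[\cite{KKSV,D15}]
If $M_c<M(Q)$, there are a solution $u$ on $[0,\infty)$ of mass $M_c$, a compact set $\mathcal K\subset L^2_x\setminus\{0\}$, and parameters $N(t)\in(0,1]$ and $x(t)\in\R$, such that
$$
N(t)^{-1/2}u\bigl(t,x(t)+\cdot/N(t)\bigr)\in\mathcal K\qquad\text{for all }t\geq0.
$$
\end{theorem}

Fix this $u$; constants may now depend on it. Enlarging $\mathcal K$, we take $N(t)$ dyadic. For some $c_0>0$, the solutions with data in $\mathcal K$ exist on $[0,c_0]$ and form a compact subset of $C_tL^2_x\cap S$. Define
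$$
t_0=0,\qquad N_j=N(t_j),\qquad t_{j+1}=t_j+c_0N_j^{-3},\qquad J_j=[t_j,t_{j+1}].
$$
A divergent sequence of scalings and translations tends weakly to zero, so compactness implies
$$
N_{j+1}\sim N_j,\qquad |x(t_{j+1})-x(t_j)|\lesssim N_j^{-1}.
$$
We redefine $x(t)$ to be linear on each $J_j$, so that $|\dot x|\lesssim N_j^2$ there. The functions $N_j^{-1/2}u(t,x(t)+\cdot/N_j)$, $t\in J_j$, still form a precompact set.

A \emph{block} is a finite union $I$ of consecutive intervals $J_j$. We write $\Lambda(I)=(\sum_{J_j\subset I}N_j^3)^{1/3}$. We use Proposition~\ref{P:refined} with $\gamma=\delta^2$.

\begin{proposition}[Long-time estimate]\label{P:long}
There is $C_1$ such that \eqref{E:hyp} holds for every block $I$ and every $N\geq C_1\Lambda(I)$. For all blocks $I$ and all $N$,
\begin{equation}\label{E:long}
Y_I(N)^2\lesssim1+(\Lambda(I)/N)^3,\qquad Y_{J_j}(N)\lesssim1.
\end{equation}
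Moreover, $\sum_jN_j^2=\infty$.
\end{proposition}

\begin{proof}
By \eqref{E:base} and compactness, $Y_{J_j}(N)\lesssim1$, and we can choose $C_1$ so that \eqref{E:hyp} holds on $J_j$ for all $N\geq\delta C_1N_j$.

Given $r>0$, divide $I$ into as few blocks as possible, each of which is a single $J_j$ or has $\Lambda\leq r$. The union of two adjacent pieces has $\Lambda>r$, so there are at most $1+2\Lambda(I)^3/r^3$ pieces.

We prove the first assertion by induction on the number of intervals in $I$. Let $N\geq C_1\Lambda(I)$. The bound on $\tau_I$ holds because it holds on each $J_j\subset I$. Take $r=\delta\Lambda(I)$. Every piece satisfies \eqref{E:hyp} at frequency $\delta N$, by the choice of $C_1$ or by induction. Hence \eqref{E:gain} gives
$$
Y_I(\delta N)^2\leq3\delta^{-3}(2\gamma\eta)^2\leq\eta^2,
$$
which closes the induction. Taking $r=N/C_1$ instead proves \eqref{E:long}.

Suppose that $\sum N_j^2<\infty$, and let $\Lambda_j=(\sum_{i\geq j}N_i^3)^{1/3}$. For $N\geq C_1\Lambda_j$, apply Proposition~\ref{P:refined} on $[t_j,t_i]$ with $t_*=t_i$, and let $i\to\infty$. Since $N_i\to0$, we have $\tau_{t_i}(N/2)\to0$. On $[t_j,\infty)$ we therefore get
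$$
Y(\delta N)\leq\eta,\qquad Y(N)\leq\delta^2Y(\delta N),\qquad \|u_N(t_j)\|_{L^2_x}\lesssim Y(\delta N).
$$
It follows that $\|u_N(t_j)\|_{L^2_x}\lesssim(\Lambda_j/N)^2$, and so $\|u_x(t_j)\|_{L^2_x}\lesssim\Lambda_j\to0$. Then $u$ is a nonzero $H^1_x$ solution with $E(u)\leq0$, contrary to \eqref{E:GN}.
\end{proof}

We next record the local conservation laws. Put
$$
p(u)=3u_x^2-\tfrac53u^6,\qquad q(u)=3u_{xx}^2-20u^4u_x^2+u^{10}.
$$
Smooth solutions of \eqref{E:kdv} satisfy
\begin{equation}\label{E:laws}
(\partial_t+\partial_x^3)u^2=\partial_xp(u),\qquad(\partial_t+\partial_x^3)e(u)=\partial_xq(u).
\end{equation}
For the solution of \eqref{E:v}, with $H=v_{xx}+v^5$, the same computation gives
\begin{equation}\label{E:flux}
\frac d{dt}\int\phi\,e(v)=-\int\phi_xq(v)+\int(\phi_t+\phi_{xxx})e(v)-2\int\cN\,(\phi H+\phi_xv_x)_x.
\end{equation}

The main step is the following local smoothing estimate. Its constant is independent of the radius.

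\begin{lemma}\label{L:good}
There is $C_0$ such that for every integer $R\geq1$ one can find $N\geq R$ and $j_R$ with
$$
\sum_{j=j_R}^{j_R+L-1}\kappa_j\leq C_0\sum_{j=j_R}^{j_R+L-1}N_j\qquad(1\leq L\leq R),
$$
where
$$
\kappa_j=\int_{J_j}\int_{|x-x(t)|\leq R/N_j}(\partial_x^2u_{\leq N})^2\,dx\,dt.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:minimal}, assuming the lemma]
Translate and rescale $u$ so that $t_{j_R}$, $x(t_{j_R})$ and $N_{j_R}$ become $0$, $0$ and $1$, and renumber the intervals from $j_R$. Let $R\to\infty$. Along a subsequence, the parameters of each interval converge, and so do the normalized data in $\mathcal K$ at its left endpoint.

By continuous dependence, the solutions converge in $C_tL^2_x$ on each interval to a solution $U$ of mass $M_c$. We denote its parameters again by $t_j$, $N_j$ and $x(t)$. They have all the properties listed above, except possibly $N_j\leq1$.

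The truncation frequencies and the radii in Lemma~\ref{L:good} tend to infinity. By weak lower semicontinuity,
$$
\int_0^{t_L}\|U_{xx}\|_{L^2_x}^2\,dt\leq C_0\sum_{j<L}N_j\qquad\text{for every }L.
$$
In particular $U(t)\in H^1_x$ for some $t$. So $U$ is a global $H^1_x$ solution, and $\|U_x(t)\|_{L^2_x}\sim1$ by \eqref{E:GN}. Interpolation gives $\|U_{xx}(t)\|_{L^2_x}\gtrsim1$.

For $t\in J_j$, half the mass lies in an interval of length $O(N_j^{-1})$. Hence $\|U(t)\|_{L^{10}_x}^{10}\gtrsim N_j^4$. This forces $N_j\lesssim1$, so $t_L\to\infty$ and $|\dot x|\lesssim1$. With $T=t_L$,
$$
T\lesssim\int_0^T\|U_{xx}\|_{L^2_x}^2\,dt\lesssim\sum_{j<L}N_j\lesssim\int_0^T\|U\|_{L^{10}_x}^{10}\,dt\lesssim T,
$$
which proves \eqref{E:means}. Finally, $|J_j|\leq T$ gives $N_j\gtrsim T^{-1/3}$ for $j<L$, and \eqref{E:tight} follows from compactness.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:good}]
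We will choose an integer $m$ large depending on $R$, and then an integer $\ell$ large depending on $m$. Implicit constants are independent of $R$, $m$ and $\ell$. Let $I=[0,t_\ell]$, choose $N$ with
$$
N^3\sim\sum_{j<\ell}N_j^2,
$$
and let $v=u_{\leq N}$. By Proposition~\ref{P:long}, $N\to\infty$ as $\ell\to\infty$. Since $N_j\leq1$, we have $\Lambda(I)\lesssim N$.

We first flatten the frequency scale. For $0\leq j<\ell$ let
$$
\nu_j=\max_{\mathcal W\ni j}\ \min_{i\in\mathcal W}N_i,
$$
where $\mathcal W$ ranges over the sets of $m$ consecutive integers in $[0,\ell)$. Put $\nu_\ell=\nu_{\ell-1}$. Then $C^{-m}N_j\leq\nu_j\leq N_j$ for $j<\ell$, so
$$
\Sigma:=\sum_{j<\ell}\nu_jN_j\gtrsim C^{-m}N^3.
$$

Call $j$ a \emph{jump} if $\nu_j\neq\nu_{j+1}$. If $\nu_j>\nu_{j+1}$, an optimal $\mathcal W$ for $j$ must end at $j$. Shifting it by one shows that $N_{j+1}\leq\nu_{j+1}<\nu_j\leq N_j$. The other case is symmetric, so $\nu_j\sim\nu_{j+1}\sim N_j$ at every jump.

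Each superlevel set of $\nu$ in $[0,\ell)$ is a union of runs of at least $m$ consecutive integers. The $\nu_j$ are dyadic, so counting crossings of each level gives
\begin{equation}\label{E:jumps}
\sum_{\text{jumps}}N_j^2\lesssim\sum_{j<\ell}|\nu_{j+1}^2-\nu_j^2|\leq\frac2m\sum_{j<\ell}\nu_j^2\leq\frac{2\Sigma}m.
\end{equation}

Let $n(t)$ be linear on each $J_j$, with $n(t_j)=\nu_j/R$. On $J_j$ we have $n\sim\nu_j/R$. Also $\dot n=0$ there unless $j$ is a jump, in which case $|\dot n|/n^2\lesssim RN_j^2$. We apply \eqref{E:flux} with
$$
\phi=\arctan\bigl(n(x-x(t))\bigr),\qquad\omega=\bigl(1+n^2(x-x(t))^2\bigr)^{-1/2}.
$$
On $J_j$,
$$
\phi_x=n\omega^2,\qquad|\phi_t+\phi_{xxx}|\lesssim\bigl(|\dot n|/n+nN_j^2\bigr)\omega.
$$

Let $\cD=\int\omega^2v_{xx}^2$. Summing the Gagliardo--Nirenberg inequality over intervals of length $1/n$ gives
$$
\int\omega^2f^{10}\lesssim\|f\|_{L^2_x}^8\int\omega^2(f_{xx}^2+n^4f^2).
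$$
We apply this to the part of $v$ above frequency $AN_j$, whose mass is uniformly small for large $A$, and use Bernstein's inequality for the rest. For every $\theta>0$ we obtain
$$
\int\omega^2v^{10}\leq\theta\cD+C_\theta N_j^4.
$$
Integration by parts and the Cauchy--Schwarz inequality give
\begin{gather*}
\int\omega v_x^2\lesssim\cD^{1/2}+n^2,\qquad\int\omega v^6\lesssim\Bigl(\int\omega^2v^{10}\Bigr)^{1/2},\\
\int\omega^2v^4v_x^2=-\tfrac15\int\omega^2v^5v_{xx}+\tfrac1{30}\int(\omega^2)_{xx}v^6.
\end{gather*}
With $\theta$ small and fixed, it follows that
$$
\int\omega^2q(v)\geq2\cD-CN_j^4,\qquad\int\omega|e(v)|\lesssim\cD^{1/2}+N_j^2.
$$
The first two terms on the right of \eqref{E:flux} therefore add up to at most
\begin{equation}\label{E:main}
-n\cD+Cn\bigl(N_j^4+\dot n^2/n^4\bigr).
\end{equation}

We turn to the last term of \eqref{E:flux}. With $l=u_{\leq\delta N}$ we have $\c N$ replaced by the difference formula
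$$
\cN=P_{\leq N}(u^5-l^5)-(v^5-l^5).
$$
Hence \eqref{E:holder}, \eqref{E:L6} and \eqref{E:long} give $|\iint\cN w|\lesssim N^{-1/2}[w]_I$.

Write $H=\sum_{K\leq N}H_K$, where $H_K=\partial_x^2u_K+u_{\leq K}^5-u_{\leq K/2}^5$. This function has frequencies $O(K)$, and $[H_K]\lesssim K^2[u_K]$ by Bernstein's inequality. By \eqref{E:long},
\begin{gather*}
[H_x]_I\lesssim\sum_{K\leq N}K^{5/2}(N/K)^{3/2}\lesssim N^{5/2},\\
[H]_{J_j}+[v_{xx}]_{J_j}+N[v_x]_{J_j}\lesssim N^{3/2}.
\end{gather*}
Since $|\partial_x^k\phi|\lesssim N_j^k$ on $J_j$ for $k\leq2$,
$$
\bigl[(\phi H+\phi_xv_x)_x\bigr]_I\lesssim N^{5/2}+\Bigl(\sum_{j<\ell}N_j^2\Bigr)^{1/2}N^{3/2}\lesssim N^3.
$$
So the last term of \eqref{E:flux} integrates to $O(N^{5/2})$. The boundary terms are $O(N^2)$.

We have $\omega\gtrsim1$ on the region defining $\kappa_j$. Integrating \eqref{E:flux} and using \eqref{E:main} and \eqref{E:jumps}, we conclude that
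\begin{equation}\label{E:average}
\sum_{j<\ell}\nu_j\kappa_j\leq C\bigl(\Sigma+R^2m^{-1}\Sigma+RN^{5/2}\bigr)\leq3C\,\Sigma,
\end{equation}
provided that $m\geq R^2$ and $\ell$ is large.

Let $C_0=6C$, and suppose that no admissible $j_R$ exists. Working from the left, we can then divide the integers in $[0,\ell)$ into runs of length at most $R$ on which $\sum\kappa_j>C_0\sum N_j$, and a remainder of length less than $R$. The remainder contributes at most $R$ to $\Sigma$. By \eqref{E:jumps} and $N_{j+1}\sim N_j$, the runs containing a jump contribute at most $C_R\Sigma/m$.

For large $m$ and $\ell$, the other runs carry more than half of $\Sigma$. As $\nu$ is constant on each of them, $\sum\nu_j\kappa_j>C_0\Sigma/2$. This contradicts \eqref{E:average}.
\end{proof}

\section{Application: Scattering for large data in $L^2$}\label{S:scatter}

\begin{theorem}[Scattering]\label{T:scatter}
If $u_0\in L^2_x$ and $M(u_0)\leq\frac{3\pi}4=\frac{\sqrt3}2M(Q)$, then the solution of \eqref{E:kdv} is global, and $\|u\|_{S(\R)}$ is bounded by an absolute constant. There are $u_\pm\in L^2_x$ such that
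$$
\lim_{t\to\pm\infty}\|u(t)-W(t)u_\pm\|_{L^2_x}=0.
$$
\end{theorem}

For nonzero $f\in H^2_x$, define
$$
\cT(f)=\int q(f)-\frac{E(f)}{M(f)}\int p(f).
$$
By \eqref{E:laws}, this is formally $E$ times the velocity of the centre of mass relative to the centre of energy. The theorem depends on the following inequality, whose proof we postpone.

\begin{lemma}\label{L:monotone}
If $f\in H^2_x$ is real and $0<M(f)\leq\frac{3\pi}4$, then $\cT(f)\gtrsim\int f^{10}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:scatter}]
It suffices to show that $M_c>\frac{3\pi}4$. Suppose not, and take $U$, $x(t)$ and $T$ from Theorem~\ref{T:minimal}. Put
$$
\lambda=\frac{E(U)}{M(U)},\qquad R=T^{1/2},\qquad\phi=R\arctan\frac{x-x(t)}R.
$$
Since $U\in C_tH^1_x\cap L^2_tH^2_x$ on $[0,T]$, the commutator in \eqref{E:v} tends to zero in $L^2_tH^1_x$ as $N\to\infty$. So \eqref{E:laws} holds for $U$ when tested against $\phi$. Using the uniform $H^1_x$ bound, we get
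\begin{equation}\label{E:virial}
\begin{aligned}
-\frac d{dt}\int\phi\,\bigl(e(U)-\lambda U^2\bigr)={}&\int\phi_x\bigl(q(U)-\lambda p(U)\bigr)\\
&+\dot x\int\phi_x\bigl(e(U)-\lambda U^2\bigr)+O(R^{-2}).
\end{aligned}
\end{equation}

Let $g=\phi_x^{1/2}U$, so that $M(g)\leq\frac{3\pi}4$. Below, $o(1)$ refers to $T\to\infty$ and is uniform on $[0,T]$. By \eqref{E:tight} and interpolation,
$$
\|g-U\|_{L^2_x}+\|g-U\|_{L^\infty_x}=o(1),\qquad\|g-U\|_{H^1_x}=o(1)\|U\|_{H^2_x}^{1/2}.
$$
In particular $E(g)-\lambda M(g)=o(1)\|U\|_{H^2_x}$. The derivatives of $\phi_x^{1/2}$ are $O(R^{-1})$, and $\dot x$ is bounded. Hence the right side of \eqref{E:virial} equals $\cT(g)+o(1)\|U\|_{H^2_x}^2$.

Integrating, and using Lemma~\ref{L:monotone} and \eqref{E:means}, we obtain
$$
T\lesssim\int_0^T\|U\|_{L^{10}_x}^{10}\,dt\lesssim T^{1/2}+o(T),
$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:monotone}]
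Write $f=\sqrt{3/2}\,u$, so that $M(u)\leq\pi/2$. Let $\av{F}=M(u)^{-1}\int F\,dx$. Let $y$ be a primitive of $2u^4$, with an additive constant to be chosen. We abbreviate
\begin{gather*}
A=\av{u_x^2},\qquad B=\av{u^6},\qquad G=\av{u^4u_x^2},\qquad D=\av{u^{10}},\\
X_2=\av{y^2u^2},\qquad X_4=\av{y^4u^2},\qquad Z=\av{y^2u^6}.
\end{gather*}
Then $\cT(f)=3M(f)\,\cT_0$, where
\begin{equation}\label{E:T0}
\cT_0=\av{u_{xx}^2}-A^2-15G+\tfrac{27}{16}D+2AB-\tfrac{15}{16}B^2.
\end{equation}
Applied to $3^{1/4}u$, \eqref{E:GN} gives $A\geq B$.

We claim that the constant in $y$ can be chosen so that
\begin{equation}\label{E:wirtinger}
X_2\leq B,\qquad X_4-X_2^2\leq Z.
\end{equation}
Use the variable $\vartheta=2\int_{-\infty}^xu^2$, which ranges over $[0,\Theta]$ with $\Theta\leq\pi$. Then $y$ is a Lipschitz function of $\vartheta$ with $y'=u^2\geq0$. The numbers $B$, $X_2$, $X_4$ and $Z$ are the means over $[0,\Theta]$ of $y'^2$, $y^2$, $y^4$ and $y^2y'^2$. Expand
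$$
y=c_0+\sum_{k\geq1}c_k\cos\frac{k\pi\vartheta}\Theta,\qquad c_k=-\frac2{k\pi}\int_0^\Theta y'\sin\frac{k\pi\vartheta}\Theta\,d\vartheta.
$$
Since $|\sin ka|\leq k\sin a$ on $[0,\pi]$, we have $|c_k|\leq|c_1|\neq0$ for $k\geq1$.

The first cosine coefficient of $y^2$ is $2c_0c_1+\sum_{k\geq1}c_kc_{k+1}$. We choose $c_0$ to make it vanish. Parseval's identity for $y^2$ then gives $X_4-X_2^2\leq(\Theta/2\pi)^2\,4Z\leq Z$. Moreover, $\sum_{k\geq2}(k^2-1)^{-1}=\frac34$, so
$$
c_0^2\leq\tfrac14\Bigl(\sum_{k\geq2}|c_k|\Bigr)^2\leq\tfrac3{16}\sum_{k\geq2}(k^2-1)c_k^2.
$$
Therefore $X_2=c_0^2+\frac12\sum_{k\geq1}c_k^2\leq\frac12\sum_{k\geq1}k^2c_k^2\leq B$, which proves the claim.

Now consider
$$
r=u_{xx}+yu_x+\tfrac12y^2u+\tfrac32u^5.
$$
Integration by parts gives
\begin{gather*}
\av{yu_xu_{xx}}=-G,\qquad\av{u^5u_{xx}}=-5G,\qquad\av{yu^5u_x}=-\tfrac13D,\\
\av{y^2uu_{xx}}=-\av{y^2u_x^2}+\tfrac43D,\qquad\av{y^3uu_x}=-3Z,\qquad\av{yuu_x}=-B.
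\end{gather*}
The terms $\av{y^2u_x^2}$ cancel in $\av{r^2}$, and we find
$$
\av{r^2}=\av{u_{xx}^2}-17G+\tfrac{31}{12}D-\tfrac32Z+\tfrac14X_4,\qquad\av{ru}=-A+\tfrac12(B+X_2).
$$
Inserting the Cauchy--Schwarz inequality $\av{r^2}\geq\av{ru}^2$ into \eqref{E:T0} yields
$$
\cT_0\geq2G-\tfrac{43}{48}D+\tfrac32Z-\tfrac14(X_4-X_2^2)+A(B-X_2)+\tfrac12BX_2-\tfrac{11}{16}B^2.
$$
By \eqref{E:wirtinger} and $A\geq B$,
\begin{align*}
\cT_0&\geq2G-\tfrac{43}{48}D+\tfrac54Z+\tfrac5{16}B^2-\tfrac12BX_2\\
&\geq2G-\tfrac{43}{48}D+\tfrac54Z-\tfrac1{16}(B^2+2BX_2).
\end{align*}

We apply the Cauchy--Schwarz inequality twice more. First, $(B+X_2)^2\leq D+2Z+X_4$, so $B^2+2BX_2\leq D+3Z$ by \eqref{E:wirtinger}. Second, $D^2=9\av{yu^5u_x}^2\leq9GZ$. Consequently
$$
\cT_0\geq2G+\tfrac{17}{16}Z-\tfrac{23}{24}D\geq\Bigl(\frac{\sqrt{34}}6-\frac{23}{24}\Bigr)D.
$$
The last coefficient is positive because $16\cdot34=544>529=23^2$.
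\end{proof}

\end{document}
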